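\documentclass[10pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{Claim}{Claim}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\newcommand{\con}[1]{\mathsf{con}({#1})}
\newcommand{\prb}[1]{\mathsf{par}({#1})}
\newcommand{\lev}[1]{\mathsf{lev}({#1})}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\tdlc}{t.d.l.c.}

\title{Groups with a cocompact parabolic subgroup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
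It is shown that, if the parabolic subgroup of a single element of a totally disconnected, locally compact group is cocompact, then it is, up to finite index, the stabiliser of a simplex at infinity for an action on a product of trees and Bruhat--Tits buildings. Nothing else is assumed about the group. In particular, a topologically simple group with flat-rank greater than $1$ has a proper cocompact parabolic subgroup if and only if it is a simple algebraic group over a local field.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{parabolic subgroup} of an element $x$ of a totally disconnected, locally compact (\tdlc) group $G$ is
$$
\prb{x} := \left\{g\in G \mid \{x^ngx^{-n}\}_{n\geq0}\text{ has compact closure}\right\}.
$$
Its \emph{Levi subgroup} is $\lev{x} := \prb{x}\cap\prb{x^{-1}}$, and its \emph{contraction group}, $\con{x}$, consists of those $g$ with $x^ngx^{-n}\to1$. A subgroup of $G$ is \emph{flat} if its elements have a common tidy subgroup. It is then free abelian modulo the normaliser of that tidy subgroup, and the rank of this quotient is its \emph{flat-rank}. The flat-rank of $G$ is the supremum of these ranks. These notions were introduced in \cite{BW,W04} by analogy with algebraic groups. The present paper shows that one property of the algebraic case, compactness of $G/\prb{x}$, is enough to recover the maximal split torus, the Weyl group and the building.

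Proper cocompact parabolic subgroups occur in isotropic simple algebraic groups over local fields and in closed groups of tree automorphisms that are $2$-transitive on ends. Earlier characterisations of these groups start from a geometric or linear structure. The closest are due to Caprace and Monod. They recognise symmetric spaces, buildings and trees among proper, geodesically complete CAT(0) spaces when every point at infinity has a cocompact stabiliser \cite[Theorem~1.3]{CM09}, or when there is a cocompact amenable group of isometries and no global fixed point at infinity \cite{CM15}. Hyperbolic groups with a cocompact amenable subgroup are treated in \cite{CCMT}, and simple groups with a linear open subgroup in \cite{CS}. In the absence of such structure, Willis \cite{W23} has shown how to enlarge a flat group by an element of its Levi subgroup. That method does not guarantee that suitable elements exist, or that the process stops.

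The main result below, Theorem~\ref{thm:main}, applies to every \tdlc~group $G$ and every $x$ such that $\prb{x}$ is cocompact. It produces an open subgroup $G^*$ of finite index and an action of $G^*$ on a product, $X$, of locally finite trees and Bruhat--Tits buildings. The action is strongly transitive at infinity and $G^*\cap\prb{x}$ is the stabiliser of a simplex at infinity. There is no hypothesis of curvature, amenability, linearity or compact generation, and none on $\lev{x}$. When $G$ is unimodular, $X$ splits off as a factor on which a closed normal subgroup of $G^*$ acts properly and cocompactly (Theorem~\ref{thm:split}). The topologically simple groups with a proper cocompact parabolic subgroup are thereby determined (Theorem~\ref{thm:simple}): \emph{those with flat-rank $1$ are the ones acting properly on a locally finite thick tree and $2$-transitively on its ends, and the others are the simple algebraic groups of rank at least $2$ over non-archimedean local fields.}

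The proof has three parts. First, a closing argument of Anosov type shows that every element of $G$ acts on $G/\prb{x}$ with a finite decomposition like that of Bia{\l}ynicki-Birula \cite{BB}. This supplies the elements needed for the method of \cite{W23}. Second, a lower bound on the share of the scale carried by certain extremal roots shows that the method terminates. Third, the resulting flat group is shown to give a $BN$-pair. The language of cocharacters used for this follows the dynamic approach to algebraic groups in \cite[Chapter~2]{CGP} and is related to the directions of \cite{BWdir}. The idea of obtaining the Moufang property from contractions is found in \cite{BS,CM15}.

Results quoted from the literature are gathered in \S\ref{sec:background}, and \S\ref{sec:tori} puts the theory of flat groups into the form required. The three parts of the proof occupy \S\ref{sec:dynamics}, \S\ref{sec:maximal} and \S\ref{sec:main}. Unimodular and simple groups are the subject of \S\ref{sec:simple}.

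\section{Background on the scale and on buildings}
\label{sec:background}

A subset of $G$ is \emph{bounded} if it has compact closure. A closed subgroup $Q$ is \emph{cocompact} if $G=CQ$ for some compact set $C$.

\subsection{Tidiness}
For $y\in G$ and a compact open subgroup $U$, put
$$
U_\pm := \bigcap_{n\geq0}y^{\pm n}Uy^{\mp n},\qquad U_0 := U_+\cap U_-,\qquad U^{(k)} := \bigcap_{|n|\leq k}y^nUy^{-n}.
$$
Then $U$ is \emph{tidy above} for $y$ if $U=U_+U_-$, and \emph{tidy} if $\bigcup_{n\geq0}y^{-n}U_-y^n$ is closed as well. Tidy subgroups exist, and for any $U$ some $\bigcap_{k=0}^ny^kUy^{-k}$ is tidy above. The \emph{scale} is $s(y)=[yUy^{-1}:yUy^{-1}\cap U]$ with $U$ tidy. The following facts come from \cite{W94,BW,Jaw}; see also the account in \cite[\S1]{W25}.

\begin{lemma}
\label{lem:tidy}
Let $U$ be tidy for $y$.
\begin{enumerate}
\item\label{t1} $\prb{y}$ and $\lev{y}$ are closed and $\con{y}$ is normal in $\prb{y}$. If $L$ is a closed subgroup normalised by $y$, then $L\cap\prb{y}=(L\cap\con{y})(L\cap\lev{y})$.
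\item\label{t2} If $u\in U$ and $y^nuy^{-n}$ lies in a fixed compact set for infinitely many $n>0$, then $u\in U_-$. Hence $U\cap\prb{y}=U_-$ and $U\cap\lev{y}=U_0$.
\item\label{t3} $U$ is tidy for every power of $y$, and each $U^{(k)}$ is tidy for $y$. For $m,n\geq1$, $Uy^mUy^nU=Uy^{m+n}U$, and the scale equals $s(y)^n$ on $Uy^nU$.
\item\label{t4} If $G$ is unimodular, then $s(y)=s(y^{-1})$.
\end{enumerate}
\end{lemma}

Some consequences will be used without comment.
\begin{itemize}
\item If $C\subseteq\prb{y}$ is compact, then $\bigcup_{n\geq0}y^nCy^{-n}$ is bounded, because $C$ is covered by finitely many cosets of $U_-$.
\item The group $D=\overline{\con{y}}$ is the increasing union of the compact groups $y^{-n}(D\cap U)y^n$, and $D\cap\prb{y^{-1}}$ is contained in $U_0$.
\item The set $\con{y^{-1}}\prb{y}$ contains $U$.
\item An open subgroup normalised by $y$ contains $\con{y}$ and $\con{y^{-1}}$.
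\end{itemize}

The next result is \cite[Proposition~3.7]{W23}. It will serve as a closing lemma.

\begin{proposition}
\label{prop:closing}
If $U$ is tidy above for $y$, then every element of $UyU$ is conjugate under $U$ to an element of $yU_0$.
\end{proposition}

\subsection{Recognition theorems}
Terminology for buildings and $BN$-pairs is that of \cite{AB}. A spherical building is \emph{compact} if the vertices of each type form a compact Hausdorff space and the set of chambers is closed in the product of these spaces.

\begin{theorem}[{\cite[Theorems 1.1, 1.2 and \S6]{GKVW}}]
\label{thm:GKVW}
Let $\Delta$ be an infinite, compact, totally disconnected, irreducible Moufang building of rank at least $2$. Then $\Delta$ is, as a compact building, the building at infinity of the Bruhat--Tits building $X$ of an adjoint absolutely simple group $\mathbf G$ over a non-archimedean local field $k$. The group of continuous automorphisms of $\Delta$, with the compact-open topology, is topologically isomorphic to $\Aut(X)$.
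\end{theorem}

The root groups of $\Delta$ generate $\mathbf G(k)^+$, which is a closed normal subgroup of $\Aut(X)$; see \cite[6.14]{BT} for closedness.

The next statement combines the locally compact form of Bowditch's characterisation of hyperbolic groups \cite{CD} with the description of hyperbolic groups that are transitive on their boundary \cite[\S8]{CCMT}.

\begin{theorem}
\label{thm:tree}
Let a $\sigma$-compact locally compact group act continuously, faithfully and transitively on a Cantor set $Y$, and properly and cocompactly on the triples of distinct points of $Y$. Then it acts continuously and properly on a thick, locally finite tree whose boundary is equivariantly homeomorphic to $Y$.
\end{theorem}

The last result is U\v{s}akov's \cite{Us}; see also \cite[\S3]{CGLT}.

\begin{theorem}
\label{thm:Usakov}
A bounded, conjugation-invariant subset of a \tdlc~group, each element of which lies in a compact subgroup, generates a bounded subgroup.
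\end{theorem}

\section{Cocharacters, tori and roots}
\label{sec:tori}

Enlarging a flat group requires elements to be replaced by powers and perturbed by compact groups. The following definition absorbs both operations.

\subsection{Cocharacters}
Call $x,y\in G$ \emph{parallel} if $\{y^nx^{-n}\}_{n\in\ZZ}$ is bounded. This is an equivalence relation, and it is unaffected when $x$ and $y$ are raised to the same non-zero power. Parallel elements have the same parabolic, Levi and contraction subgroups.

\begin{definition}
A \emph{cocharacter} of $G$ is a symbol $[x]/m$ with $x\in G$ and $m\geq1$, where $[x]/m=[y]/n$ if $x^n$ and $y^m$ are parallel. The set of cocharacters is $\cX(G)$. The cocharacters $[x]/m$ and $[y]/m$ are \emph{asymptotic} if $\{y^nx^{-n}\}_{n\geq0}$ is bounded.
\end{definition}

Rational multiples are defined by $\frac kl([x]/m)=[x^k]/lm$. If $L$ is a closed subgroup, then $\cX(L)\subseteq\cX(G)$. For $\lambda=[x]/m$, the groups $\prb{\lambda}$, $\lev{\lambda}$ and $\con{\lambda}$ are those of $x$, and $\lambda$ is called \emph{cocompact} if $\prb\lambda$ is. The group $G$ acts on $\cX(G)$ by conjugation. Directly from the definitions, $g\lambda=\lambda$ if and only if $g\in\lev{\lambda}$, and $g\lambda$ is asymptotic to $\lambda$ if and only if $g\in\prb{\lambda}$.

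\begin{lemma}
\label{lem:parallel}
Let $U$ be tidy for $y$.
\begin{enumerate}
\item\label{p1} If $z\in Uy^nU$ with $n\geq1$, then $[z]$ is conjugate under $U$ to $n[y]$.
\item\label{p2} If $z$ is parallel to $y$, then $z^j\in y^jU_0$ for some $j\geq1$.
\item\label{p3} Asymptotic cocharacters are conjugate.
\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{p1} Elements of $y^nU_0$ are parallel to $y^n$, and Proposition~\ref{prop:closing} applies.

\eqref{p2} We have $z\in\lev{z}=\lev{y}$, and $U_0$ is open in $\lev{y}$. The permutation $U_0c\mapsto U_0y^{-1}cz$ of $U_0\backslash\lev{y}$ has the finite orbit $\{U_0y^{-j}z^j\}_{j\in\ZZ}$. Some power of it therefore fixes the coset $U_0$.

\eqref{p3} Suppose that $c_n=y^nx^{-n}$ is bounded for $n\geq0$. Then $c_{n+d}=uc_n$ for some $n\geq0$, $d\geq1$ and $u\in U$. Hence $c_nx^dc_n^{-1}=u^{-1}y^d$, and \eqref{p1} applies.
\end{proof}

By \eqref{p2} and Lemma~\ref{lem:tidy}\eqref{t3}, the number
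$$
\sigma_G([x]/m) := \tfrac1m\log s(x^{-1})
$$
depends only on the cocharacter.

\subsection{Tori}

\begin{definition}
Let $H\leq G$ have a compact normal subgroup $K$ such that $H/K$ is finitely generated and abelian. The set $V=\{[h]/m\mid h\in H,\ m\geq1\}$ is called a \emph{torus}, and $H$ is said to \emph{realise} it. For $A\subseteq V$, put $\lev{A}:=\bigcap_{\lambda\in A}\lev{\lambda}$.
\end{definition}

Such a group $H$ is flat by \cite[\S4.1]{SW}, and it is contained in $\lev{V}$.

\begin{lemma}
\label{lem:torus}
Let $V$ be a torus realised by $H$.
\begin{enumerate}
\item\label{v1} The rule $[h]+[h']=[hh']$ makes $V$ a finite-dimensional vector space over $\QQ$. The sum of two cocharacters is the same in every torus containing them.
\item\label{v2} Asymptotic elements of $V$ are equal.
\item\label{v3} For each $g\in G$, the set $\{\lambda\in V\mid g\in\prb{\lambda}\}$ is a convex cone.
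\end{enumerate}
\end{lemma}
\begin{proof}
Since $h^nh'^{-n}\in (hh'^{-1})^nK$, this sequence is bounded for $n\geq0$ if and only if $\langle hh'^{-1}\rangle$ is bounded. That gives \eqref{v2}. It also identifies $V$ with $(H/H_b)\otimes\QQ$, where $H_b\geq K$ is the group of elements of $H$ that generate bounded subgroups.

Suppose that $h_1,h_1'$ lie in a group realising another torus and are parallel to $h,h'$ respectively. Then $\{h^{-n}h_1^n\}_{n\in\ZZ}$ is a bounded subset of $\lev{h'}$, so $h'^{-n}h^{-n}h_1^nh_1'^n$ is bounded. Hence $hh'$ is parallel to $h_1h_1'$, and \eqref{v1} follows.

If $g\in\prb{h}\cap\prb{h'}$, then $\{h'^ngh'^{-n}\}_{n\geq0}$ is a bounded subset of $\prb{h}$. Hence $g\in\prb{hh'}$, which gives \eqref{v3}.
\end{proof}

The next proposition is \cite[Theorem~4.1]{W23} in the present language. Willis's argument is repeated because we need to know that the new generators are parallel to the old ones.

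\begin{proposition}
\label{prop:extend}
If $V$ is a torus and $\mu\in\cX(\lev{V})$, then there is a torus $V+\QQ\mu$ spanned by $V$ and $\mu$.
\end{proposition}
\begin{proof}
It may be supposed that $G=\lev{V}$ and $\mu=[y]$. Let $H$ and $K$ be as in the definition. Then $H$ normalises a compact open subgroup $U'$, because it is flat. Its conjugation orbits on $G$ are bounded, because $H=K\langle h_1\rangle\cdots\langle h_r\rangle$ for some $h_i$. Choose $n$ such that $U=\bigcap_{k=0}^ny^kU'y^{-k}$ is tidy above for $y$. A finite index subgroup of $H$ fixes the cosets $y^kU'$, $0\leq k\leq n$, under conjugation and so normalises $U$. A further finite index subgroup, $F$, fixes $yU$ as well.

Put $E=\{e\in FU\mid eye^{-1}\in yU_0\}$. Each $e\in E$ normalises every $y^kUy^{-k}$ and hence $U_0$. Thus $E$ is the stabiliser of $yU_0$ in $FU$, and is a closed subgroup containing $U_0$. The group $K'=E\cap(F\cap K)U$ is compact and normal in $E$, and $E/K'$ is finitely generated and abelian. Since $y$ commutes with $E$ modulo $U_0\leq K'$, the group $\langle y\rangle E$ realises a torus. Finally, $UE=UF$ by Proposition~\ref{prop:closing}, and $uf$ is parallel to $f$ for all $u\in U$ and $f\in F$. Hence $E$ realises $V$.
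\end{proof}

Say that $\lambda$ and $\mu$ \emph{commute} if $\mu\in\cX(\lev{\lambda})$. By Proposition~\ref{prop:extend}, this means that they lie in a common torus, and so the relation is symmetric; compare \cite[\S5]{W23}.

\subsection{Roots}
Let $V$ be a torus realised by $H$, and put $Z=\lev{V}$. Non-zero linear functionals on $V$ will be identified when they are positive multiples of one another. For such a functional $\alpha$, put
$$
G_\alpha := \bigcap\left\{\prb{\lambda}\mid\lambda\in V,\ \alpha(\lambda)\geq0\right\},
$$
and call $\alpha$ a \emph{root} if $G_\alpha\neq Z$. Lemmas~\ref{lem:torus}\eqref{v3} and~\ref{lem:tidy}\eqref{t1} give
\begin{equation}
\label{eq:root}
G_\alpha\cap\prb{\lambda}=Z\ \text{ if }\alpha(\lambda)<0,\qquad G_\alpha=(G_\alpha\cap\con{\lambda})Z\ \text{ if }\alpha(\lambda)>0.
\end{equation}
For a root $\alpha$, write $\sigma_\alpha$ for $\sigma_{G_\alpha}$. By \eqref{eq:root}, $\sigma_\alpha(\lambda)$ is positive if $\alpha(\lambda)>0$, and it is zero otherwise.

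If $V'\supseteq V$ is another torus, its groups will be written $Z'$ and $G'_\beta$. When $\beta$ is a root of $V'$ with $\beta|_V\neq0$, the group $G'_\beta$ lies in $G_{\beta|_V}$ and meets $Z$ in $Z'$. Hence $\beta|_V$ is a root of $V$.

If $U$ is tidy for $H$, then $U\cap Z$ and the groups $U\cap G_\alpha$ are the eigenfactors of \cite{W04}. The factorisation of $U$ and of the scale in \cite[Theorems 6.8 and 6.12]{W04} may be applied to a finitely generated subgroup of $H$ that maps onto $H/K$, acting on any closed subgroup containing $Z$. This gives the following; see also \cite{W25}.

\begin{theorem}
\label{thm:roots}
The set of roots of $V$ is finite. If $L\geq Z$ is a closed subgroup, then $Z$ and the groups $L\cap G_\alpha$ generate an open subgroup of $L$, and $\sigma_L(\lambda)=\sum_\alpha\sigma_{L\cap G_\alpha}(\lambda)$ for all $\lambda\in V$.
\end{theorem}

\begin{proposition}
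\label{prop:generate}
For each $\lambda\in V$, $Z\con{\lambda}=\langle Z,\,G_\alpha\mid\alpha(\lambda)>0\rangle$.
\end{proposition}
\begin{proof}
Call the right side $J$. It is contained in the left side by \eqref{eq:root}. For the converse, it may be supposed that $\lambda=[h]$. Put $D=\overline{\con{h}}$ and $D_0=D\cap U$, with $U$ tidy for $h$. Every $h'\in H$ normalises $D$. Hence, for large $n$, conjugation by $h^nh'$ maps $D_0$ into itself, and it follows that $D\leq\prb{n\lambda+[h']}$.

Let $L$ be the intersection of those $\prb{\nu}$, $\nu\in V$, that contain $D$. By the last paragraph, each root $\alpha$ with $\alpha(\lambda)\leq0$ is negative on some such $\nu$, and so $L\cap G_\alpha=Z$. Theorem~\ref{thm:roots} now shows that $J\cap L$ is open in $L$. Since it contains $h$, it contains $\con{h}$.
\end{proof}

\section{The action of a single element on $G/\prb{\lambda}$}
\label{sec:dynamics}

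For algebraic groups, the first part of the next proposition says that any two simplices of the spherical building lie in an apartment.

\begin{proposition}
\label{prop:key}
Let $\lambda,\mu\in\cX(G)$ with $Q=\prb\lambda$ cocompact, and put
$$
\Omega := \left\{gQ\in G/Q\mid g\lambda\text{ commutes with }\mu\right\}.
$$
\begin{enumerate}
\item\label{k1} $G/Q=\con{\mu}\Omega$, and $\Omega$ is a finite union of compact $\lev\mu$-orbits.
\item\label{k2} The conjugates of $\lambda$ that commute with $\mu$ form finitely many $\lev{\mu}$-orbits, and each of them is cocompact as a cocharacter of $\lev{\mu}$.
\end{enumerate}
\end{proposition}
\begin{proof}
It may be supposed that $\mu=[y]$. Let $U$ be tidy for $y$ and put $E=\langle y\rangle U_0$. The set $\Omega$ is invariant under $\lev\mu$, and in particular under $E$.

\begin{Claim}
\label{c:periodic}
A point lies in $\Omega$ if and only if it is fixed by an element of $y^nU_0$ for some $n\geq1$. If $g\lambda$ commutes with $\mu$, then such an element may be found in $\lev{g\lambda}$.
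\end{Claim}

If $g\lambda$ commutes with $\mu$, then $\lev{g\lambda}$ contains an element parallel to a positive power of $y$, and Lemma~\ref{lem:parallel}\eqref{p2} applies. Conversely, suppose that $z\in y^nU_0$ fixes $gQ$, and write $g\lambda=[x]/m$. Then $z\in\prb{x}$. The cluster points of the sequence $(x^kzx^{-k})_{k\geq0}$ form a non-empty compact set that is stable under conjugation by $x$. Let $l$ be one of them, so that $l\in\lev{x}$. Lemma~\ref{lem:parallel}\eqref{p1}, applied to $l$ in the group $\prb{x}$, shows that $[z]=q[l]$ for some $q\in\prb{x}$. Hence $qg\lambda$ commutes with $\mu$, and $gQ=qgQ$ lies in $\Omega$.

It follows that $E\zeta$ is a finite union of $U_0$-orbits, and is compact, for each $\zeta\in\Omega$. Proposition~\ref{prop:closing} also yields, for all $k\geq0$ and $n\geq1$:
\begin{equation}
\label{eq:shadow}
\text{if }\omega\in U^{(k)}y^nU^{(k)}\omega,\text{ then }U^{(k)}\omega\text{ meets }\Omega.
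\end{equation}

\begin{Claim}
\label{c:isolated}
For each $\zeta\in\Omega$, the orbit $E\zeta$ is relatively open in $\overline\Omega$.
\end{Claim}

Write $\zeta=gQ$ and choose $z\in y^nU_0\cap\lev{g\lambda}$ as in Claim~\ref{c:periodic}. The group $D=\overline{\con{-g\lambda}}$ is $\sigma$-compact and is normalised by $z$. Its orbit $D\zeta$ is open, and the stabiliser $D_\zeta$ is compact. By Baire's theorem, $O=(D\cap U)\zeta$ is open.

Let $\zeta'\in O\cap\Omega$. The sum of the invariant probability measures on the $U_0$-orbits in $E\zeta'$ is a finite, $z$-invariant measure with support $E\zeta'$. By Poincar\'e recurrence, there is $d\in D\cap U$ such that $d\zeta\in E\zeta'$ and $z^jd\zeta\in O$ for infinitely many $j$ of each sign. For these $j$, the element $z^jdz^{-j}$ lies in the compact set $(D\cap U)D_\zeta$. Since $z^j\in U_0y^{nj}$, Lemma~\ref{lem:tidy}\eqref{t2} gives $d\in U_0$. Hence $\zeta'\in E\zeta$. Thus the open set $EO$ meets $\Omega$ in the compact set $E\zeta$, and it therefore meets $\overline\Omega$ in the same set.

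\begin{Claim}
\label{c:return}
If $\zeta\in\Omega$, $\omega\in U\zeta$ and $y^n\omega\in U\zeta$ for infinitely many $n>0$, then $\omega\in U_-E\zeta$.
\end{Claim}

Write $\omega=u\omega'$ with $u\in U_-$ and $\omega'\in U_+\zeta$. Then $y^n\omega'\in U\zeta$ for the same values of $n$. Fix $k$, choose such an $n\geq k$, and write $y^n\omega'=v_+v_-\zeta$ with $v_\pm\in U_\pm$. Choose $m\geq k$ with $y^m\zeta\in U_0\zeta$. Since $y^{-j}U_+y^j$ and $y^jU_-y^{-j}$ lie in $U^{(k)}$ for $j\geq k$, we have
$$
y^{-m}\omega'\in U^{(k)}\zeta\quad\text{and}\quad y^{m+n}\,(y^{-n}v_+^{-1}y^n)\,\omega'=y^mv_-\zeta\in U^{(k)}\zeta.
$$
Hence $\omega'\in y^mU^{(k)}y^{m+n}U^{(k)}\omega'$. By Lemma~\ref{lem:tidy}\eqref{t3} and \eqref{eq:shadow}, $U^{(k)}\omega'$ meets $\Omega$. As this holds for every $k$, $U_0\omega'$ meets $\overline\Omega$, and so $\omega'\in\overline\Omega$. Then $y^{-m}\omega'$ lies in $\overline\Omega\cap U^{(k)}\zeta$, which by Claim~\ref{c:isolated} is contained in $E\zeta$ when $k$ is large. Therefore $\omega'\in E\zeta$, as required.

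\smallskip
Since $G/Q$ is compact, $U$ has finitely many orbits on it. Choose $\zeta_1,\dots,\zeta_r\in\Omega$, one from each orbit that meets $\Omega$. For any $\omega\in G/Q$, the sequence $(y^n\omega)_{n\geq0}$ visits some $U$-orbit infinitely often, and that orbit meets $\Omega$ by \eqref{eq:shadow}. Claim~\ref{c:return} then gives $y^n\omega\in U_-E\zeta_i$ for some $n$ and $i$. Hence $G/Q=\prb\mu\Omega=\con\mu\Omega$. If $\omega$ itself lies in $\Omega$, then the compact set $E\omega$ meets $U^{(k)}E\zeta_i$ for every $k$, and so $\omega\in E\zeta_i$. Thus $\Omega$ is a finite union of $U_0$-orbits. This proves \eqref{k1}, and shows that the stabiliser in $\lev\mu$ of any point of $\Omega$ is cocompact.

Finally, if $g\lambda$ and $g'\lambda$ commute with $\mu$ and $gQ=g'Q$, then they are asymptotic cocharacters of $\lev\mu$. They are conjugate in that group by Lemma~\ref{lem:parallel}\eqref{p3}, and \eqref{k2} follows.
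\end{proof}

Applying \eqref{k2} to the members of a basis, one after another, gives the following.

\begin{corollary}
\label{cor:key}
Let $\lambda$ be cocompact, let $A$ be a subspace of a torus and put $L=\lev{A}$. Then $G\lambda\cap\cX(L)$ is a finite union of $L$-orbits, and each of its members is cocompact in $L$.
\end{corollary}

\section{A maximal torus spanned by conjugates}
\label{sec:maximal}

Conjugates of a cocompact cocharacter will now be adjoined to a torus for as long as possible. The scale of an element bounds the number of roots that are positive on it, but Proposition~\ref{prop:extend} replaces that element by a power at every step. A different reason for termination is therefore needed. The first lemma shows that certain roots have opposites.

\begin{lemma}
\label{lem:opposite}
Let $V$ be a torus, $\lambda\in V$ be cocompact and $\alpha$ be a root with $\alpha(\lambda)<0$. Put $L=\lev{\ker\alpha}$. Then there are $\xi\in L\lambda\cap\cX(\lev{V})$ and a root $\beta$ of $V+\QQ\xi$ such that $\beta|_V=-\alpha$ and $\beta(\xi)<0$. In particular, $-\alpha$ is a root of $V$.
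\end{lemma}
\begin{proof}
By Corollary~\ref{cor:key}, $Q=L\cap\prb\lambda$ is cocompact in $L$. Apply Proposition~\ref{prop:key} in $L$ with $\mu=\lambda$, noting that $L\cap\lev\lambda=\lev V$. Suppose that $L\cap\con\lambda$ fixes $\Omega$ pointwise. Then $L/Q=\Omega$ is a finite union of compact $\lev V$-orbits, one of which is the single point $Q$. Hence $Q$ is open in $L$ and contains $L\cap\con{-\lambda}$. By \eqref{eq:root}, that contradicts $\alpha$ being a root.

There is therefore $\xi\in L\lambda\cap\cX(\lev V)$ with $L\cap\con\lambda\not\leq\prb\xi$. Proposition~\ref{prop:generate}, applied to $V'=V+\QQ\xi$ in $L$, gives a root $\beta$ with $L\cap G'_\beta\neq Z'$ and $\beta(\lambda)>0>\beta(\xi)$. The first condition forces $\beta$ to vanish on $\ker\alpha$, and so $\beta|_V=-\alpha$.
\end{proof}

\begin{proposition}
\label{prop:bound}
Let $\lambda$ be cocompact. For a torus $V$ containing $\lambda$, let $d(V)$ be the dimension of the span of the roots that are negative on $\lambda$. Then $d(V)$ is bounded independently of $V$.
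\end{proposition}
\begin{proof}
For each conjugate $\xi$ of $\lambda$ that commutes with $\lambda$, put $\tau(\xi)=\sigma_G(\lambda)-\sigma_{\prb\xi}(\lambda)$. This number is constant on $\lev\lambda$-orbits, and so takes finitely many values by Proposition~\ref{prop:key}\eqref{k2}. Let $\epsilon>0$ be a lower bound for its positive values. In any torus containing $\lambda$ and $\xi$, Theorem~\ref{thm:roots} gives
\begin{equation}
\label{eq:tau}
\tau(\xi)=\sum\left\{\sigma_\beta(\lambda)\mid\beta(\lambda)>0>\beta(\xi)\right\}.
\end{equation}

The roots of $V$ that are negative on $\lambda$ generate a pointed cone. Let $\alpha$ span an extremal ray of this cone. Choose $\mu\in\ker\alpha$ such that $\gamma(\mu)<0$ for every other root $\gamma$ with $\gamma(\lambda)<0$. Then $\con\mu\leq\prb\lambda$ by Proposition~\ref{prop:generate}. Let $\xi$ be given by Lemma~\ref{lem:opposite} and put $V'=V+\QQ\xi$. That lemma and \eqref{eq:tau} show that $\tau(\xi)>0$. Since $\xi$ is conjugate to $\lambda$ under $\lev\mu$, we also have $\con\mu\leq\prb\xi$.

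Let $\beta$ be any root of $V'$ with $\beta(\lambda)>0>\beta(\xi)$. The last inclusion and \eqref{eq:root} imply that $\beta(\mu)\leq0$. Since $\xi$ is cocompact, Lemma~\ref{lem:opposite} shows that $-\beta$ is a root of $V'$. Its restriction to $V$ is a root that is negative on $\lambda$ and not negative on $\mu$, and so equals $\alpha$. Hence $G'_\beta\leq G_{-\alpha}$ for every $\beta$ occurring in \eqref{eq:tau}. Theorem~\ref{thm:roots}, applied to $V'$ and $G_{-\alpha}$, now gives
$$
\sigma_{-\alpha}(\lambda)\geq\tau(\xi)\geq\epsilon.
$$
The sum of $\sigma_\gamma(\lambda)$ over all roots $\gamma$ of $V$ is $\sigma_G(\lambda)$. The cone therefore has at most $\sigma_G(\lambda)/\epsilon$ extremal rays, and $d(V)\leq\sigma_G(\lambda)/\epsilon$.
\end{proof}

\begin{proposition}
\label{prop:maximal}
Let $\lambda$ be cocompact and suppose that $G=\langle\prb\lambda,\prb{-\lambda}\rangle$. Then there is a torus $V$ containing $\lambda$ such that $\Xi(V):=G\lambda\cap\cX(\lev V)$ is a finite spanning subset of $V$.
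\end{proposition}
\begin{proof}
Put $Q=\prb\lambda$. For a torus $V$ containing $\lambda$, put
$$
V_0=\{\nu\in V\mid\con{-\lambda}\leq\lev\nu\}.
$$
By Proposition~\ref{prop:generate}, $V_0$ is the common kernel of the roots negative on $\lambda$, and so $d(V)=\dim V/V_0$. Among the tori that contain $\lambda$ and are spanned by conjugates of $\lambda$, choose $V$ with $d(V)$ as large as possible. Let $\xi\in\Xi(V)$, and let $H'$ realise $V'=V+\QQ\xi$. Since $V\cap V'_0=V_0$, maximality gives $V'=V+V'_0$.

Let $\nu\in V'_0$. The orbit $\lev\nu Q/Q$ is compact by Proposition~\ref{prop:key}, and it is open because $\con{-\lambda}\leq\lev\nu$. Its stabiliser is thus an open subgroup containing $H'$, and so contains $\con{\pm\lambda}$. Since $G=\langle\con{\lambda},\con{-\lambda}\rangle\lev\lambda$, the orbit is all of $G/Q$. Hence $G=\lev\nu\prb\xi$, and Lemma~\ref{lem:tidy}\eqref{t1} yields $\prb\nu=\lev\nu(\con\nu\cap\prb\xi)$. The group $\con\nu\cap\lev\nu$ is bounded and normalised by $H'$, and so lies in $\lev\xi$. It follows that $\con\nu\leq\prb\xi$. The same holds for $-\nu$.

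Every root of $V'$ that is negative on $\xi$ therefore vanishes on $V'_0$, and so does not vanish on $V$. By Theorem~\ref{thm:roots}, $\lev V\cap\prb\xi$ is open in $\lev V$. It is cocompact by Corollary~\ref{cor:key}, and hence has finite index. That corollary now shows that the image, $\Sigma$, of $\Xi(V)$ under the map $g\lambda\mapsto gQ$ is finite.

If some $\xi\in\Xi(V)$ is not in $V$, replace $V$ by $V+\QQ\xi$, and repeat. The set $\Xi(V)$ does not grow, while the number of conjugates of $\lambda$ in $V$ does. Those conjugates map injectively to $\Sigma$, by Lemma~\ref{lem:torus}\eqref{v2}. The process therefore stops, at a torus with the required properties.
\end{proof}

\section{The building determined by a cocompact parabolic subgroup}
\label{sec:main}

In this section the torus just found is shown to have a Weyl group and to give rise to a building, which is then identified.

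\begin{theorem}
\label{thm:main}
Let $G$ be a \tdlc~group and let $x\in G$ be such that $\prb x$ is cocompact. Then there are an open subgroup $G^*$ of finite index in $G$ and a continuous action of $G^*$ on a product $X=X_1\times\dots\times X_n$, $n\geq0$, in which each $X_i$ is either
\begin{itemize}
\item a thick, locally finite tree; or
\item the Bruhat--Tits building of an absolutely simple algebraic group of rank at least $2$ over a non-archimedean local field,
\end{itemize}
such that:
\begin{enumerate}
\item\label{m1} $G^*$ acts strongly transitively on the spherical building at infinity of $X$;
\item\label{m2} $G^*\cap\prb x$ is the stabiliser of a simplex of that building; and
\item\label{m3} $G^*$ has a flat subgroup with flat-rank at least $\dim X$.
\end{enumerate}
\end{theorem}

The empty simplex is allowed in \eqref{m2}. It can occur only if $\prb x$ is open, that is, if $s(x)=1$. In particular, $n\geq1$ whenever $s(x)>1$.

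\begin{proof}
\setcounter{Claim}{0}
Put $\lambda=[x]$. If $\lambda=0$, take $G^*=G$ and $n=0$. Suppose then that $\lambda\neq0$. The subgroup $\langle\prb\lambda,\prb{-\lambda}\rangle$ is open and cocompact, and so has finite index. Replace $G$ by it.

Let $V$ and $\Xi=\Xi(V)$ be as in Proposition~\ref{prop:maximal}, let $H$ realise $V$, and put $Z=\lev V$. Let $N$ be the stabiliser of the set $\Xi$. By Lemma~\ref{lem:torus}\eqref{v1}, $N$ acts linearly on $V$, with kernel $Z$. Thus $W=N/Z$ is a finite linear group that permutes the roots. Fix a $W$-invariant inner product on $V$, and write $W_\mu$ for the stabiliser of $\mu\in V$.

\begin{Claim}
\label{c:regular}
There is a cocompact $a\in V$, on which no root vanishes, such that $\lev a=Z$ and
$$
P:=\prb a=\langle Z,\,G_\alpha\mid\alpha(a)>0\rangle\leq\prb x.
$$
\end{Claim}

Let $\mu,\xi\in V$ be cocompact. For small rational $\epsilon>0$, $\prb{\mu+\epsilon\xi}$ contains $\con\mu$ by Proposition~\ref{prop:generate}. It also contains $\lev\mu\cap\prb\xi$, which is cocompact in $\lev\mu$ by Proposition~\ref{prop:key}. Hence $\mu+\epsilon\xi$ is cocompact.

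Take a basis $\xi_1=\lambda,\xi_2,\dots,\xi_m$ of $V$ from $\Xi$. Put $a=\xi_1+\epsilon_2\xi_2+\dots+\epsilon_m\xi_m$, each $\epsilon_i>0$ being small enough in terms of its predecessors. Then $a$ is cocompact, no root vanishes on it, and $W_a$ is trivial. Also, a root that is non-zero on $\lambda$ has the same sign on $a$.

By Theorem~\ref{thm:roots}, $Z$ is open in $\lev a$. For $\xi\in\Xi$, it follows that $\lev a\cap\con\xi\leq Z$, so that $\lev a\cap\lev\xi=\lev a\cap\prb\xi$. This subgroup is open and cocompact in $\lev a$. Hence $Z$ has finite index in $\lev a$, and $\cX(\lev a)=\cX(Z)$. Thus $\lev a$ preserves $\Xi$ and, since $W_a$ is trivial, it equals $Z$. The remaining assertions follow from Proposition~\ref{prop:generate}.

\begin{Claim}
\label{c:Bruhat}
$\lev\mu\subseteq\prb{w'a}\,W_\mu\,\prb{wa}$ for all $\mu\in V$ and $w,w'\in W$.
\end{Claim}

Suppose first that $g\in G$ and that $ga$ commutes with $a$. Then $a$ belongs to $\cX(\lev{ga})=\cX(\lev{gV})$, and so $gV+\QQ a$ is a torus. Hence $g\Xi\subseteq\cX(\lev a)=\cX(Z)$, which implies that $g\in N$.

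Now $wa$ is cocompact in $\lev\mu$. By Proposition~\ref{prop:key}\eqref{k1}, applied in that group, each element of $\lev\mu$ lies in $\prb{w'a}\,l\,\prb{wa}$ for some $l\in\lev\mu$ such that $lwa$ commutes with $w'a$. By the first paragraph, $l\in N$, and $l$ fixes $\mu$.

\smallskip
Let $\Phi^*$ be the set of roots that are negative on some element of $Wa$.

\begin{Claim}
\label{c:reflection}
For each $\alpha\in\Phi^*$, the reflection $r_\alpha$ in $\ker\alpha$ belongs to $W$.
\end{Claim}

Let $\alpha(wa)<0$. Choose $\mu\in\ker\alpha$ such that $W_\mu$ fixes $\ker\alpha$ pointwise, so that $W_\mu\subseteq\{1,r_\alpha\}$. If $W_\mu$ were trivial, Claim~\ref{c:Bruhat} with $w'=w$ would give $G_\alpha\leq\lev\mu\leq\prb{wa}$, contrary to \eqref{eq:root}.

\smallskip
The set $\Phi^*$ is $W$-invariant, and hence $\Phi^*=-\Phi^*$. Let $W^*$ be the group generated by the $r_\alpha$, and $N^*$ its preimage in $N$. Let $\mathcal C$ be the chamber containing $a$ for the hyperplanes $\ker\alpha$, $\alpha\in\Phi^*$, and let $S$ be the set of reflections in its walls. Then $(W^*,S)$ is a finite Coxeter system \cite[V.3]{Bou}.

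Let $\mathcal T$ be the open convex cone on which all roots outside $\Phi^*$ are positive. It contains $Wa$, and hence the $W^*$-fixed vector $\sum_{w\in W^*}wa$. It therefore meets every face of $\mathcal C$. For $J\subseteq S$, choose $\mu_J\in\mathcal T\cap\overline{\mathcal C}$ whose stabiliser in $W^*$ is $\langle J\rangle$. When $J=\{r\}$, write $\mu_r$, and choose it generically in its wall so that $W_{\mu_r}=\{1,r\}$. A root that is non-zero on $\mu_J$ has the same sign on $a$. Hence Proposition~\ref{prop:generate} gives
\begin{equation}
\label{eq:sandwich}
\con{\mu_J}\leq P\leq\prb{\mu_J}.
\end{equation}

\begin{Claim}
\label{c:BN}
The group $G^*:=\langle P,N^*\rangle$ is open and has finite index in $G$, and $(P,N^*)$ is a $BN$-pair in $G^*$ with Coxeter system $(W^*,S)$. Its standard parabolic subgroups are the closed subgroups $P_J=G^*\cap\prb{\mu_J}$.
\end{Claim}

If $\alpha$ is a root with $\alpha(a)<0$, then $\alpha\in\Phi^*$ and $G_\alpha=r_\alpha G_{-\alpha}r_\alpha$. Thus $G^*$ contains $Z$ and every $G_\alpha$, and is open by Theorem~\ref{thm:roots}. It has finite index because $P$ is cocompact.

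By Lemma~\ref{lem:torus}\eqref{v2}, an element of $N$ lies in $\prb\mu$ only if it fixes $\mu$. In particular, $P\cap N^*=Z$. For $r\in S$ and $w\in W^*$, \eqref{eq:sandwich} and Claim~\ref{c:Bruhat} give
$$
rPw\subseteq\prb{\mu_r}w=\con{\mu_r}\lev{\mu_r}w\subseteq PwP\cup PrwP.
$$
If $r=r_\alpha$ with $\alpha(a)>0$, then $rPr$ contains $G_{-\alpha}$ and so is not contained in $P$. The axioms for a $BN$-pair therefore hold. The group $G^*\cap\prb{\mu_J}$ contains $P$ and meets $W^*$ in $\langle J\rangle$, and so it equals $P_J$. This proves the claim. The case $w=1$ above shows moreover that $P_r=\prb{\mu_r}$.

\smallskip
Let $\Delta$ be the building of this $BN$-pair. It is a thick, compact, totally disconnected spherical building, on which $G^*$ acts continuously and strongly transitively. Since $P\leq\prb x$, the group $G^*\cap\prb x$ is the stabiliser of a simplex. By Theorem~\ref{thm:roots}, the flat-rank of $H$ is the dimension of the span of the roots, which is at least $|S|$. It remains to identify the irreducible factors of $\Delta$.

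Let $S_1,\dots,S_n$ be the irreducible components of $S$. Let $\Delta_i$ be the corresponding factor, whose chamber set is $G^*/P_{S\setminus S_i}\cong P_{S_i}/P$, and let $R_i$ be the kernel of the action of $G^*$ on it. By \eqref{eq:sandwich}, the normal subgroup $\overline{\con{\mu_J}}$ of $P_J$ acts trivially on $P_J/P$. Take $J=S_i$ and use \eqref{eq:root}, conjugating by $r_\beta$ when $\beta(\mu_{S_i})<0$. This gives
\begin{equation}
\label{eq:kernel}
G_\beta\leq ZR_i\quad\text{for every root $\beta$ with }\beta(\mu_{S_i})\neq0.
\end{equation}

Fix $r=r_\alpha\in S_i$ with $\alpha(a)>0$, and put $L=\lev{\mu_r}$. Let $\pi=P_r/P$ be the corresponding panel, with the two points $p=P$ and $q=rP$. The only roots vanishing on $\mu_r$ are $\pm\alpha$. Hence, by Proposition~\ref{prop:generate} applied in $L$, the stabilisers of $p$ and $q$ in $L$ are $G_\alpha$ and $G_{-\alpha}$. Their intersection is $Z$. Since $P=\con{\mu_r}G_\alpha$, the group $G_\alpha$ is transitive on $\pi\setminus\{p\}$, and $L$ is $2$-transitive on $\pi$. It follows that
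$$
D=\overline{L\cap\con a}\quad\text{and}\quad D'=\overline{L\cap\con{-a}}
$$
are transitive on $\pi\setminus\{p\}$ and $\pi\setminus\{q\}$ respectively. They are $\sigma$-compact, are normalised by $Z$ and have compact point stabilisers.

Choose $h\in H$ with $[h]$ a positive multiple of $a$, and let $U$ be tidy for $h$ in $L$. Then $O=(D\cap U)q$ is compact and open in $\pi$, and
\begin{equation}
\label{eq:NS}
hO\subseteq O,\qquad\bigcap_{j\geq0}h^jO=\{q\},\qquad\bigcup_{j\geq0}h^{-j}O=\pi\setminus\{p\}.
\end{equation}
Since $\Delta$ is thick, $hO\neq O$, and so $\pi$ is infinite. The countably many sets $dh^jO$ with $d\in D$ form a base for $\pi\setminus\{p\}$. Being homogeneous, $\pi$ is therefore a Cantor set.

\begin{Claim}
\label{c:Moufang}
If $|S_i|\geq2$, then $\Delta_i$ is Moufang, and the image of $G^*$ in $\Aut(\Delta_i)$ contains its root groups.
\end{Claim}

Every half-apartment of $\Delta_i$ is a translate of one of the form
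$$
\{wP\mid w\in\langle S_i\rangle,\ \alpha(wa)>0\},
$$
with $\alpha$ as above. It suffices to find a subgroup of $G_\alpha$ that is transitive on $\pi\setminus\{p\}$ and acts trivially on each panel having two chambers in this half-apartment. Such a panel is $wP_t/P$, where $t\in S_i$ and $\alpha(w\mu_t)>0$, and $\overline{\con{w\mu_t}}$ acts trivially on it.

List these cocharacters $w\mu_t$ as $\nu_1,\dots,\nu_k$. Put $D_0=G_\alpha$ and $D_j=\overline{D_{j-1}\cap\con{\nu_j}}$. Each $D_j$ is closed and normalised by $Z$. Since $G_\alpha\leq\prb{\nu_j}$ and $G_\alpha\cap\lev{\nu_j}=Z$, Lemma~\ref{lem:tidy}\eqref{t1} gives $D_{j-1}\leq D_jZ$. Hence $G_\alpha=D_kZ$. As $Z$ fixes $q$, the subgroup $D_k$ has the required properties. It induces the whole root group, because that group acts freely on $\pi\setminus\{p\}$.

\begin{Claim}
\label{c:rank1}
If $S_i=\{r\}$, then $G^*$ acts continuously on a thick, locally finite tree with boundary $\Delta_i$.
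\end{Claim}

Identify $\Delta_i$ with $\pi$. Since $P$ is maximal in each $P_t$, $t\in S$, the group $G^*$ is generated by $Z$ and the groups $G_\beta$. Hence $G^*=LR_i$ by \eqref{eq:kernel}. It suffices to show that Theorem~\ref{thm:tree} applies to the closure, $\Gamma$, of the image of $L$ in the homeomorphism group of $\pi$.

Let $m$ be a non-zero $D$-invariant Radon measure on $\pi\setminus\{p\}$, and $m'$ a non-zero $D'$-invariant one on $\pi\setminus\{q\}$. They are unique up to scalars, and so are rescaled by the elements of $Z$. For $\zeta\neq p,q$, the orbits $(D\cap U)\zeta$ and $(D'\cap U)\zeta$ are open. Hence both measures are, near $\zeta$, multiples of the $U$-invariant measure on $U\zeta$. Therefore $f=dm/dm'$ is positive and locally constant on $\pi\setminus\{p,q\}$, and
$$
f(z\zeta)=\chi(z)f(\zeta)\qquad(z\in Z)
$$
for a positive character $\chi$ of $Z$. By \eqref{eq:NS}, $h$ shrinks $m$ and expands $m'$, so that $\chi(h)<1$. Since the $\langle h\rangle$-translates of the compact set $O\setminus hO$ partition $\pi\setminus\{p,q\}$, the function $f$ tends to $0$ at $q$ and to $\infty$ at $p$. The compact sets $O_t=\{q\}\cup\{f\leq t\}$, $t>0$, thus form a base of neighbourhoods of $q$, and $zO_t=O_{\chi(z)t}$.

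For $c\geq1$, put $Z_c=\{z\in Z\mid c^{-1}\leq\chi(z)\leq c\}$. Fix $d\in D$. As $z$ ranges over $Z_c$, the points $zdz^{-1}q=zdq$ stay in a compact subset of $\pi\setminus\{p\}$, and so the elements $zdz^{-1}$ stay in a compact subset of $D$. Since $z(dO_t)\subseteq(zdz^{-1})O_{ct}$, the set $Z_c$ is equicontinuous at $dq$. The same argument with $D'$ deals with the point $p$. By the Arzel\`a--Ascoli theorem, the symmetric set $Z_c$ has relatively compact image in $\Gamma$.

Let $A$ be a compact open set of distinct triples. The orbit $U(p,q)$ contains $U_1p\times O$, where $U_1$ is the stabiliser of $O$ in $U$, and so it is open. By $2$-transitivity, there is a compact $C\subseteq L$ such that the first two coordinates of each triple in $A$ form a pair in $C(p,q)$. If $g\in L$ and $gA$ meets $A$, then $g\in CzC^{-1}$ for some $z\in Z$ that maps a point of the compact set $\{\zeta\mid(p,q,\zeta)\in C^{-1}A\}$ into that set. Hence $z\in Z_c$, with $c$ depending only on $A$. The open set $\{\gamma\in\Gamma\mid\gamma A\cap A\neq\emptyset\}$ is therefore relatively compact. Thus $\Gamma$ is locally compact and $\sigma$-compact, and acts properly on distinct triples. That action is cocompact, because every triple may be moved into $\{p\}\times\{q\}\times(O\setminus hO)$. This proves the claim.

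\smallskip
Let $X_i$ be the tree of Claim~\ref{c:rank1} when $|S_i|=1$, and otherwise the building provided by Claim~\ref{c:Moufang} and Theorem~\ref{thm:GKVW}. Then $G^*$ acts continuously on $X=X_1\times\dots\times X_n$, which has dimension $|S|$ and has $\Delta$ as its building at infinity.
\end{proof}

The rank of $X$ need not be apparent from the action on $G/\prb x$, as the following example shows.

\begin{example}
Let $G=PGL(n,\QQ_p)$, $n\geq3$, and $x=\mathrm{diag}(p,1,\dots,1)$. Then $G/\prb x$ is a projective space and $G$ is $2$-transitive on it, just as in the case of a tree. The conjugates of $[x]$ correspond to decompositions of $\QQ_p^n$ into a line and a hyperplane. Proposition~\ref{prop:maximal} stops when $\Xi$ consists of the $n$ decompositions determined by a basis. Then $W$ is the symmetric group, $P$ is a Borel subgroup and $\dim X=n-1$.
\end{example}

\section{Unimodular groups and simple groups}
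\label{sec:simple}

The action in Theorem~\ref{thm:main} may have a large kernel, and its image need not be closed. For unimodular groups, both effects can be confined to a separate factor.

\begin{theorem}
\label{thm:split}
Suppose, in Theorem~\ref{thm:main}, that $G$ is unimodular. Then $G^*$ has a closed normal subgroup $M$ that acts properly and cocompactly on $X$ and satisfies $G^*=M(G^*\cap\lev x)$. The homomorphism
$$
G^*\to\Aut(X)\times G^*/M
$$
has compact kernel and closed, cocompact image.
\end{theorem}
\begin{proof}
Keep the notation $V$, $Z$, $a$, $P$ and $\mu_J$ of the previous proof. No root is negative on $\mu_S$, and so $\sigma_G(-\mu_S)=0$. By Lemma~\ref{lem:tidy}\eqref{t4}, $\sigma_G(\mu_S)=0$ as well. Hence every root lies in $\Phi^*$. If $w_0$ is the longest element of $W^*$, it follows that $w_0Pw_0^{-1}\leq\prb{-a}$.

Put $D=\overline{\con a}$, so that $P=DZ$. Then $D$ acts transitively, with compact stabilisers, on the open set of chambers of $\Delta$ opposite to $P$. Since $D$ is $\sigma$-compact, this action is proper. For $v\in X$, the stabiliser $D_v$ maps into a compact subgroup of $\Aut(X)$ that fixes the chamber $P$. It thus has relatively compact orbits in that open set, and so $D_v$ is compact.

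Let $\mathcal R$ be the union of the $G^*$-conjugates of $D$. Each element of $\mathcal R$ lies in a compact subgroup and fixes a chamber at infinity. It therefore fixes a sector of $X$ pointwise, and in particular preserves types in $X$. For a cell $e$ of $X$, let $G_e$ be its pointwise stabiliser in $G^*$. Write $G^*=CP$ with $C$ compact. Then $\mathcal R=\bigcup_{g\in C}gDg^{-1}$, and $C^{-1}v$ is finite for each $v\in X$. Hence $\mathcal R\cap G_e$ is bounded. By Theorem~\ref{thm:Usakov}, the closed subgroup, $M_e$, that it generates is a compact normal subgroup of $G_e$.

We show that $M_e$ is transitive on the alcoves containing $e$. Since residues are gallery-connected, it may be supposed that $e$ is a panel. Let $c_1$ and $c_2$ be alcoves containing it. As $X$ is thick, there are apartments $A_j\supseteq c_j$ sharing a half-apartment whose wall contains $e$ and which contains neither $c_j$. The conjugate of $D$ belonging to a chamber at infinity of this half-apartment has an element $d$ with $dA_1=A_2$. This element fixes a sector in the half-apartment, and hence all of the half-apartment. Thus $d\in M_e$ and $dc_1=c_2$.

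Fix an alcove $c$ and let $e$ range over its non-empty faces, including $c$. The groups $M_e\cap G_c$ are compact and normal in $G_c$, and so their product, $K$, is a compact group. Put $K_e=M_eK$. Then $K_e$ is transitive on the alcoves containing $e$, and $K_e\cap G_c=K$. Hence $K_e\cap G_{e'}=K_{e'}$ whenever $e\subseteq e'$. The development of the simple complex of groups $(K_e)$ therefore maps onto $X$ by a covering \cite[II.12]{BH}, which is an isomorphism because $X$ is simply connected. It follows that the group $M$ generated by the $K_e$ is transitive on alcoves and that $M\cap G_c=K$. Since $G_c$ is open and $K$ is compact, $M$ is closed and acts properly.

Every element of $\mathcal R$ fixes an alcove, and so lies in $M$. Hence $M=\overline{\langle\mathcal R\rangle}$, which is normal in $G^*$. Each $G_\alpha$ lies in $MZ$, and so $G^*=MZ$, where $Z\leq\lev x$. Finally, the homomorphism in the statement is proper because $M$ acts properly. Its image is cocompact because it contains the cocompact image of $M$ in the first factor and projects onto the second.
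\end{proof}

In particular, if $G$ is also compactly generated, then it is quasi-isometric to $X\times G^*/M$. Unimodularity cannot be omitted from the theorem.

\begin{example}
Let $G=\QQ_p^2\rtimes GL(2,\QQ_p)$ and $x=\mathrm{diag}(p,1)$. Then $\prb x$ is cocompact and $X$ is the tree of $PGL(2,\QQ_p)$. The two roots carried by $\QQ_p^2$ lie outside $\Phi^*$. A normal subgroup of $G^*$ that acts non-trivially on $X$ contains $\QQ_p^2$, and so does not act properly.
\end{example}

\begin{theorem}
\label{thm:simple}
Let $G$ be a topologically simple \tdlc~group. Then $\prb x$ is proper and cocompact for some $x\in G$ if and only if one of the following holds.
\begin{enumerate}
\item\label{s1} $G$ is isomorphic to a closed group of automorphisms of a thick, locally finite tree that is $2$-transitive on the set of ends.
\item\label{s2} $G$ is isomorphic to $\mathbf G(k)^+$, where $k$ is a non-archimedean local field and $\mathbf G$ is an adjoint absolutely simple $k$-group of $k$-rank at least $2$.
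\end{enumerate}
The flat-rank of $G$ is equal to $1$ in the first case and is greater than $1$ in the second.
\end{theorem}
\begin{proof}
Suppose that $\prb x$ is proper and cocompact. Then $G$ is infinite and non-abelian. Being topologically simple, it is unimodular and has no proper open subgroup of finite index. Hence $G^*=G$ and $n\geq1$, and then $M=G$ in Theorem~\ref{thm:split}. Each kernel $R_i$ is trivial, and so \eqref{eq:kernel} forces $n=1$. Thus $G$ acts properly and faithfully on $X=X_1$, and is a closed subgroup of $\Aut(X)$. If $X$ is a tree, then \eqref{s1} holds. Otherwise, by Claim~\ref{c:Moufang} in the proof of Theorem~\ref{thm:main}, $G$ contains the closed normal subgroup $\mathbf G(k)^+$ of $\Aut(X)$, and so is equal to it.

Conversely, in case \eqref{s1} the parabolic subgroup of a translation is the stabiliser of its repelling end. In case \eqref{s2}, an element of a split torus that generates an unbounded subgroup has as its parabolic subgroup the intersection of $G$ with a proper parabolic $k$-subgroup. These subgroups are proper and cocompact.

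The lower bounds on the flat-rank are given by Theorem~\ref{thm:main}\eqref{m3}, see also \cite{BRW}. The upper bound in case \eqref{s1} holds because $G$ is hyperbolic \cite{BMW}.
\end{proof}

\begin{remark}
(1) It matters that the cocompact subgroup is parabolic. Neretin's group is simple and acts transitively on a Cantor set, with elements having north--south dynamics, but it is of neither type in Theorem~\ref{thm:simple}. Its point stabilisers are cocompact, and the theorem shows that none of its proper parabolic subgroups is.\\
(2) The results above start from an element with scale greater than $1$. They do not decide the question, recalled at the end of \cite{W23}, of whether every non-discrete, compactly generated, topologically simple \tdlc~group has such an element.
\end{remark}

\end{document}
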